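\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Counting magic angles]{Quadratic growth and an almost sure Weyl law for the magic angles of twisted bilayer graphene}
\author{Claude}
\date{Autonomous unpublished manuscript}

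\begin{document}
\begin{abstract}
We count the complex magic parameters of the chiral model of twisted bilayer graphene. For the Bistritzer--MacDonald potential we prove that their number in a disc of radius $R$ is of exact order $R^2$. If any smooth tunneling potential is perturbed by a fixed Gaussian potential, which has all the symmetries of the model and subexponentially decaying variances, then the magic parameters almost surely obey a Weyl law. The decay condition is sharp: the Weyl law fails for every non-zero real analytic potential. These results rest on an asymptotic identity between the number of magic parameters and the exponential squeezing of the bands.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
When two sheets of graphene are twisted against each other by a \emph{magic angle}, the central electronic bands flatten \cite{BM11}. In the chiral limit \cite{TKV19} they become exactly flat, and the magic angles are the eigenvalues of a compact non-selfadjoint operator \cite{BEWZ22}. This article is about how many such eigenvalues there are.

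Becker, Oltman and Vogel \cite{BOV24} showed that a given small angle is very unlikely to be magic once a random tunneling potential, chosen according to that angle, has been added. We fix the potential, random or not, and study all of its magic angles at once.

We first describe the model. Put $\omega=e^{2\pi i/3}$, $a_j=\frac43\pi i\omega^j$, $\Lambda=a_0\Z\oplus a_1\Z$ and $X=\C/\Lambda$. A \emph{tunneling potential} is a smooth function on $\C\ni x=x_1+ix_2$ with
\begin{equation}\label{eq:sym}
U(x+a_j)=\bar\omega U(x),\qquad U(\omega x)=\omega U(x),\qquad \overline{U(\bar x)}=U(x).
\end{equation}
The standard one is the Bistritzer--MacDonald potential
\[
U_{\rm BM}(x)=\sum_{j=0}^2\omega^je^{(x\bar\omega^j-\bar x\omega^j)/2}.
\]
With $2D_{\bar x}=-2i\partial_{\bar x}$ and $U_-(x)=U(-x)$, the chiral Hamiltonian is
\[
\begin{pmatrix}0&D(\alpha)\\ D(\alpha)^*&0\end{pmatrix},\qquad D(\alpha)=2D_{\bar x}+\alpha\,\cU,\qquad \cU=\begin{pmatrix}0&U\\ U_-&0\end{pmatrix},
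\]
where $1/\alpha$ is proportional to the twisting angle. One calls $\alpha\in\C$ \emph{magic} if there is a flat band at energy zero. By \cite{BEWZ22,BHZa}, see \cite[Theorem 2]{Zw24}, this happens if and only if $D(\alpha)$ has a non-trivial kernel on
\[
\cH=\{u\in L^2_{\rm loc}(\C;\C^2);\ u(x+a_j)=\diag(\omega,\bar\omega)u(x)\}.
\]
We always let $D(\alpha)$ act on $\cH$, with domain $\cH\cap H^1_{\rm loc}$. There $D(0)$ is invertible. The multiplicity $m(\alpha)$ is the algebraic multiplicity of $-1/\alpha$ as an eigenvalue of the compact operator $D(0)^{-1}\cU$. We write
\[
N(\Omega)=\sum_{\alpha\in\Omega}m(\alpha),\qquad N(R)=N(\{|\alpha|\le R\}),\qquad V=UU_-,\qquad W=\int_X|V|\,dx.
\]

\section{Main results}
\subsection{The Bistritzer--MacDonald potential}
\begin{thm}\label{thm1}
Let $U=U_{\rm BM}$. There is a $C>0$ such that
\[
R^2/C\le N(R)\le CR^2\qquad\text{for all }R\ge C.
\]
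\end{thm}
The upper bound holds for every potential, by the Weyl inequalities, so the content of the theorem is the lower bound. Watson and Luskin \cite{WL21} proved the existence of the first real magic angle. Becker, Humbert and Zworski \cite{BHZ23} proved that $N(R)\to\infty$, using trace formulas (see also \cite{BEWZ22,Ze26}) and the transcendence of $\pi$. That argument gives no rate. Numerical pictures of the magic set and questions about its structure can be found in \cite{Zw24}. At the magic parameters produced by our proof the kernel of $D(\alpha)$ has dimension at least two. So we also obtain the optimal growth rate in the theorem of \cite{BHZb} that infinitely many magic parameters are degenerate.

\subsection{Random tunneling potentials -- an almost sure Weyl law}
Let $\cP$ be the real Hilbert space of $L^2_{\rm loc}$ functions satisfying \eqref{eq:sym}. Let $(\psi_n)_{n\ge1}$ be an orthonormal basis of $\cP$ with $-\Delta\psi_n=\mu_n^2\psi_n$ and $\mu_1\le\mu_2\le\dots$. Then $\psi_1$ is a multiple of $U_{\rm BM}$. Given any tunneling potential $U_0$ and independent standard real Gaussians $\gamma_n$, put
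\begin{equation}\label{eq:rand}
U=U_0+\sum_{n\ge1}\sigma_n\gamma_n\psi_n,\qquad 0<\sigma_n=\mO(\mu_n^{-\infty}).
\end{equation}
Almost surely this is again a tunneling potential. It does not depend on the twisting angle.

\begin{thm}\label{thm2}
Assume that $\log(1/\sigma_n)=o(\mu_n)$. Then almost surely, for every bounded $\Omega\subset\C$ whose boundary has measure zero,
\begin{equation}\label{eq:weyl}
N(R\Omega)=\frac{R^2|\Omega|}{2\pi^2}\int_X|U(x)U(-x)|\,dx+o(R^2),\qquad R\to\infty.
\end{equation}
In particular $N(R)\sim WR^2/2\pi$.
\end{thm}
The leading term is the phase space integral
\[
(2\pi)^{-2}\iint_{T^*X}\#\{\alpha\in R\Omega;\ \det(\xi_1+i\xi_2+\alpha\,\cU(x))=0\}\,dx\,d\xi.
\]
In an averaged sense no potential has more magic angles than this, and analytic potentials have fewer.

\begin{thm}\label{thm3}
For every tunneling potential,
\[
\limsup_{R\to\infty}\frac1{R^2}\int_0^RN(r)\frac{dr}r\le\frac W{4\pi}.
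\]
If $U\not\equiv0$ is real analytic, for instance if $U=U_{\rm BM}$, the inequality is strict and \eqref{eq:weyl} fails.
\end{thm}
Take $U_0=U_{\rm BM}$ and $\sigma_n=\delta\exp(-\mu_n^\nu)$ with $\delta,\nu>0$. The Weyl law then holds almost surely if $\nu<1$, and fails almost surely if $\nu\ge1$.

Probabilistic Weyl laws for non-selfadjoint operators go back to Hager and Sj\"ostrand \cite{HS08,Sj09}. Almost sure versions for scalar operators are due to Bordeaux Montrieux and Sj\"ostrand \cite{BMS10}. The Weyl law of \cite{BOV24} counts the eigenvalues of the tunneling operator at one fixed angle, whereas \eqref{eq:weyl} counts the magic angles themselves. That analyticity can lower a determinant below its Weyl value is familiar from the work of Melin and Sj\"ostrand \cite{MS02}.

We do not prove that $N(R)/R^2$ converges for $U_{\rm BM}$. Nor do we address the spacing of the real magic parameters, for which see \cite{TKV19,DZZ25}.

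\subsection{Magic angles and squeezing of bands}
For $j\in\Z/3\Z$ let $\cH_j=\{u\in\cH;\ u(\omega x)=\omega^ju(x)\}$. Then $D(\alpha)$ maps $\cH_j$ to $\cH_{j+1}$, and accordingly $m=m_0+m_1+m_2$. If $t_1\le t_2\le\dots$ are the singular values of $D(\alpha)|_{\cH_j}$, put
\[
S_j(\alpha)=\sum_k\log_+\frac1{t_k}\in[0,\infty],\qquad S=S_0+S_1+S_2.
\]
The $t_k$ are band energies at the center of the Brillouin zone. Thus $S$ is the total amount of the exponential squeezing of bands discovered in \cite{BEWZ22}.

\begin{thm}\label{thm4}
For every tunneling potential and every $j$ there are subharmonic functions $\varphi_{j,R}$, defined on discs $|\beta|<L(R)$ with $L(R)\to\infty$, such that
\[
\Delta\varphi_{j,R}=\frac{2\pi}{R^2}\sum_\alpha m_j(\alpha)\delta_{\alpha/R},\qquad
\varphi_{j,R}(\beta)=\frac W{12\pi}|\beta|^2-\frac{S_j(R\beta)}{R^2}+o(1),
\]
uniformly as $R\to\infty$. In particular, by Jensen's formula,
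\begin{equation}\label{eq:sum}
\int_0^RN(r)\frac{dr}r+\frac1{2\pi}\int_0^{2\pi}S(Re^{i\theta})\,d\theta=\frac W{4\pi}R^2+o(R^2).
\end{equation}
\end{thm}

\subsection{Outline of the paper}
Section \ref{sec:sv} contains estimates on singular values. Theorems \ref{thm4} and \ref{thm3} are proved in Section \ref{sec:count}. In Section \ref{sec:lift} we show that disorder forces $S=o(R^2)$, which gives Theorem \ref{thm2}. In Section \ref{sec:BM} we take $U=U_{\rm BM}$ and show that $S_0(R)+S_0(iR)$ stays below $WR^2/6\pi$ by a multiple of $R^2$, which gives Theorem \ref{thm1}. The appendix recalls two facts on ordinary differential equations.

\subsection{Notation and conventions}
Constants $C,c>0$ may change from line to line, and $\|\cdot\|$ is the $L^2$ norm over a fundamental domain of $\Lambda$ or the operator norm. The number of singular values of $D(\alpha)$ in $[0,\tau]$ is $n(\alpha,\tau)$. We put $u\wedge v=u_1v_2-u_2v_1$ and $J(u_1,u_2)=(-u_2,u_1)$. Since $\tr\cU=0$,
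\begin{equation}\label{eq:wr}
2D_{\bar x}(u\wedge v)=D(\alpha)u\wedge v+u\wedge D(\alpha)v.
\end{equation}
By \emph{compactness of subharmonic functions} we mean \cite[Theorem 4.1.9]{Ho83}. If subharmonic functions $\varphi_n$ are locally uniformly bounded above and do not tend to $-\infty$ locally uniformly, then a subsequence converges in $L^1_{\rm loc}$ to a subharmonic $\varphi$, and along it $\limsup\varphi_n\le\varphi$ at every point.

\section{Singular values and Grushin problems}\label{sec:sv}
\subsection{Singular vectors}
Let $|\alpha|=R\ge1$, and let $u$ be in the span of the singular vectors of $D(\alpha)$ with singular values $\le\tau\le1$. Semiclassical ellipticity with $h=1/R$, see \cite[Chapter 14]{Zw12}, gives for all $k$
\begin{equation}\label{eq:reg}
\|u\|_{C^k}+\tau^{-1}\|D(\alpha)u\|_{C^k}\le C_kR^{k+2}\|u\|,\qquad
\|1_{|D_x|>C_*R}\,u\|_{L^\infty}\le C_kR^{-k}\|u\|.
\end{equation}
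Here $C_*$ depends only on $\|U\|_{L^\infty}$, and $C_k$ on finitely many derivatives of $U$. The same holds for $D(\alpha)^*$. The third symmetry in \eqref{eq:sym} is not needed in this section.

Put $r_S=4\pi/(3\sqrt3)$. The rotation by $\omega$ fixes the points $0,\pm r_S$ of $X$. The Weierstrass function of $\Lambda$ satisfies $\wp(\omega x)=\omega\wp(x)$, so its two zeros are $\pm r_S$. Since $\omega r_S=r_S-a_2$,
\begin{equation}\label{eq:van}
\text{every smooth }u\in\cH_0\text{ vanishes at }\pm r_S,\text{ and so }u/\wp\text{ is bounded}.
\end{equation}
The spaces $\cH_j$, and the use of $\wp$ to pass between them, come from \cite{BHZb}.

\subsection{Grushin problem}
We recall the construction of \cite{HS08,Sj09}, see \cite[Section 3]{BOV24}. Let $P$ be the restriction of $D(\alpha)$ to a symmetry class. Augment $P$ by its singular vectors with singular values $\le1$. For a perturbation $Q$ acting between the same spaces, with $\|Q\|\le1/2$, the augmented problem for $P+Q$ is invertible. The entries $E,E_\pm,E_{-+}$ of the inverse are holomorphic in $Q$ and have norm $\le2$. Moreover,
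\begin{equation}\label{eq:gr}
(P+Q)^{-1}=E-E_+E_{-+}^{-1}E_-,\quad dE_{-+}=-E_-\,dQ\,E_+,\quad
\tfrac18t_k(E_{-+})\le t_k(P+Q)\le t_k(E_{-+}).
\end{equation}
The remaining singular values of $P+Q$ are $\ge1/2$. Hence
\begin{equation}\label{eq:grS}
\sum_k\log_+\frac1{t_k(P+Q)}=-\log|\det E_{-+}|+\mO(n(\alpha,2)).
\end{equation}
If $P+Q=D(\alpha')|_{\cH_j}$, then $\det E_{-+}$ vanishes at $\alpha'=\alpha$ to order $m_j(\alpha)$, see \cite{SZ07}.

\subsection{The number of small singular values}
\begin{lem}\label{lem:count}
Let $|\alpha|\le R$, $R^{1/3}\le\tau\le R$ and $d=\min(|U|,|U_-|)+\tau/R$. Let $Y\subset X$ be closed. Among the $u$ supported in $Y$, we have $\|D(\alpha)u\|\ge2\tau\|u\|$ on a subspace of codimension at most
\[
C\int_{\dist(x,Y)\le R^{-1/2}}\big(Rd^{-1/2}+\tau^2d^{-1}\big)\,dx,
\]
where $C$ depends only on $\|U\|_{C^1}$.
\end{lem}
\begin{proof}
Put $d_+=|U|+\tau/R$, $d_-=|U_-|+\tau/R$ and $r=c(Rd^{-1/2}+\tau^2d^{-1})^{-1/2}$. Since $d\ge R^{-2/3}$ we have $r\le cd$. So for small $c$ the functions $d_\pm$ and $r$ vary by bounded factors on $B(x,2r(x))$. Cover $X$ by discs $B=B(y,r(y))$ whose doubles have bounded overlap.

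Let $g=\diag((d_-/d_+)^{1/4},(d_+/d_-)^{1/4})$, so that $|g^{\pm1}|^2\le Cd^{-1/2}$. The moduli of the two off-diagonal entries of $\alpha g\,\cU g^{-1}$ differ by $\mO(\tau d^{-1/2})=\mO(1/r)$. The oscillation of $\alpha g(y)\,\cU(x)g(y)^{-1}$ over $x\in2B$ is $\mO(Rrd^{-1/2})=\mO(1/r)$. This matrix is therefore within $\mO(1/r)$ of a constant normal matrix $M$. The matrix $e^{i(\bar xM+xM^*)/2}$ is unitary, and $v=e^{i(\bar xM+xM^*)/2}g(y)u$ satisfies
\[
|2D_{\bar x}v|\le C|gD(\alpha)u|+Cr^{-1}|gu|\quad\text{on }2B.
\]
Let $\eta>0$. By interior ellipticity, Rellich's theorem and scaling, we have
\[
r^{-1}\|v\|_B\le\eta(\|2D_{\bar x}v\|_{2B}+r^{-1}\|v\|_{2B})
\]
if $v$ satisfies $\mO_\eta(1)$ linear conditions. Impose them for every $B$ meeting $Y$. Square, multiply by $d(y)^{1/2}$ and sum. For small $\eta$ the last term is absorbed, and
\[
\tau^2\|u\|^2\le C\int d^{1/2}r^{-2}|gu|^2\le C\eta^2\int d^{1/2}|gD(\alpha)u|^2\le C\eta^2\|D(\alpha)u\|^2.
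\]
The number of discs used is at most a constant times the integral of $r^{-2}$ over their union.
\end{proof}
If $\tau=R^{1/3}$, then $\tau^2d^{-1}\le Rd^{-1/2}$. So for $|\alpha|\le R$ and large $R$,
\begin{equation}\label{eq:n}
n(\alpha,\tau)\le CR\max(\tau,R^{1/3})\quad(\tau\le R),\qquad n(\alpha,3)\le CR\int_X|U|^{-1/2}dx.
\end{equation}

\section{Counting magic angles}\label{sec:count}
\subsection{Proof of Theorem \ref{thm4}}
Step 1 is a variant of Quillen's computation of the curvature of the determinant line bundle \cite{Qu85}. By a diagonal argument it is enough to work on a fixed disc $|\beta|<L$.

1. Put $h=1/R$ and $P=hD(R\beta)=2hD_{\bar x}+\beta\,\cU$. Fix $f\in C^\infty(]0,\infty[)$ with $0\le f(s)\le\frac12\log_+(1/s)$ and $f(s)=-\frac12\log s$ for $s\le\frac12$. For small $\varepsilon>0$ let $f_\varepsilon(s)=f(s/\varepsilon^2)$ and
\[
\Sigma(\beta)=\tr_{\cH_j}f_\varepsilon(P^*P).
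\]
By \eqref{eq:n},
\begin{equation}\label{eq:SS}
|\Sigma(\beta)-S_j(R\beta)|\le Cn(R\beta,\varepsilon R)+\int_1^{\varepsilon R}n(R\beta,\tau)\frac{d\tau}\tau\le C\varepsilon R^2+o(R^2).
\end{equation}
Extend $g(s)=sf_\varepsilon'(s)$ to an element of $C_c^\infty(\R)$, with almost holomorphic extension $\tilde g$. Where $P$ is invertible, $\partial_\beta\Sigma=\tr_{\cH_j}g(P^*P)P^{-1}\cU$. We differentiate this using the Helffer--Sj\"ostrand formula and the identity $P(w-P^*P)^{-1}P^{-1}=(w-PP^*)^{-1}$. The result is $\Delta\Sigma=K$, where
\[
K(\beta)=-\frac4\pi\int\partial_{\bar w}\tilde g(w)\,\tr_{\cH_j}\big[(w-P^*P)^{-1}\cU^*(w-PP^*)^{-1}\cU\big]L(dw)
\]
is smooth for all $\beta$. By \eqref{eq:gr}, $\Sigma+m_j(\alpha)\log|\beta-\alpha/R|$ is bounded near $\alpha/R$. Hence, as distributions,
\begin{equation}\label{eq:lap}
\Delta\Sigma=K-2\pi\sum m_j(\alpha)\delta_{\alpha/R}.
\end{equation}

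2. For fixed non-real $w$ the operator in square brackets is a semiclassical pseudo-differential operator of order $-4$. Its trace norm is $\mO(h^{-2}|\Ima w|^{-2})$, because each resolvent has Hilbert--Schmidt norm $\mO(h^{-1}|\Ima w|^{-1})$. Its composition with a non-trivial rotation has trace $o(h^{-2})$. Indeed, a $\delta$-neighborhood of the three fixed points contributes $\mO(\delta h^{-2})$, and the rest is negligible by pseudolocality. So the trace on $\cH_j$ is one third of the trace on $\cH$, up to $o(h^{-2})$. By dominated convergence,
\[
h^2K(\beta)\longrightarrow\frac1{12\pi^2}\iint k(x,\xi,\beta)\,dx\,d\xi
\]
uniformly. Here $k$ is defined like $K$, with $P$ replaced by the matrix $p=\zeta+\beta\,\cU(x)$, $\zeta=\xi_1+i\xi_2$.

3. Formula \eqref{eq:lap} also holds for $p$, with Dirac masses at the zeros of $\det p=\zeta^2-\beta^2V(x)$. Integrating it over $(x,\xi)$ gives
\[
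\iint k\,dx\,d\xi=\Delta\rho+4\pi W,\qquad \rho(\beta)=\iint\tr f_\varepsilon(p^*p)\,dx\,d\xi.
\]
We have $0\le\tr f_\varepsilon(p^*p)\le2\log_+(C\varepsilon/|\det p|)$. The set $\{\zeta;\ |\zeta^2-a|\le s\}$ has area $\mO(s)$, uniformly in $a$. Thus $\rho=\mO(\varepsilon)$.

We have shown that $h^2K$ is the Laplacian of a continuous function of the form $W|\beta|^2/12\pi+\mO(\varepsilon)+o(1)$. Let $\varphi_{j,R}$ be this function minus $h^2\Sigma$. The theorem follows from \eqref{eq:SS} and \eqref{eq:lap} if we let $\varepsilon\to0$ slowly. \qed

\subsection{Analytic potentials}
An analytic $U$ can be written as $U(x,\bar x)$ with $U(z,w)$ holomorphic, and similarly for $\cU$ and $V$. If $\ell(z,w)$ is holomorphic and
\begin{equation}\label{eq:ode}
\partial_w\ell=-\tfrac i2\alpha\,\cU(z,w)\ell,
\end{equation}
then $D(\alpha)\ell(x,\bar x)=0$.

\begin{proof}[Proof of Theorem \ref{thm3}]
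The inequality follows from \eqref{eq:sum}. For the strict inequality it suffices, by Fatou's lemma, to show that $\liminf R^{-2}S(Re^{i\theta})>0$ for almost all $\theta$. This is a version of \cite[Theorem 5]{BEWZ22}, and we give a direct proof.

The function $V$ is periodic, $V(0)=0$ and $V\not\equiv0$, so it is not antiholomorphic. Pick $y$ with $V(y)\partial_xV(y)\ne0$. For all but two values of $\theta$, one branch $\lambda$ of $\sqrt V$ satisfies $\Ima(e^{i\theta}\partial_x\lambda)(y)<0$. Choose $w_0$ close to $\bar y$ with $-ie^{i\theta}\lambda(y)(\bar y-w_0)>0$. Solve \eqref{eq:ode} with $\alpha=Re^{i\theta}$ and $\ell=(1,\lambda/U)$ at $w=w_0$. By Lemma \ref{lem:ode}, for $x$ near $y$,
\[
\log|\ell(x,\bar x)|=R\phi(x)+\mO(1),\qquad \phi(x)=\Rea\Big(-\frac i2e^{i\theta}\int_{w_0}^{\bar x}\lambda(x,w)\,dw\Big).
\]
Here $\Delta\phi=2\Ima(e^{i\theta}\partial_x\lambda)<0$. Multiply $\ell$ by $e^{Rg(x)}$ with a suitable holomorphic quadratic polynomial $g$. We may then assume that $-2c|x-y|^2\le\phi\le-c|x-y|^2$ on a small disc $B(y,2\delta)$.

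Let $\chi\in C_c^\infty(B(y,2\delta))$ equal $1$ on $B(y,\delta)$. A holomorphic polynomial $f$ of degree $\le\eta R$ satisfies $\sup_{B(y,2\delta)}|f|\le C_\delta C^{\eta R}\|f\|_{L^2(B(y,\delta/4))}$. For small $\eta$ it follows that $\|D(\alpha)(\chi f\ell)\|\le e^{-c'R}\|\chi f\ell\|$. Hence $n(\alpha,e^{-c'R})\ge\eta R$ and $S(\alpha)\ge c'\eta R^2$.
\end{proof}

\section{Lifting the small singular values}\label{sec:lift}
As in \cite{Sj09,BOV24}, we first find one good perturbation and then show that most perturbations are good. As there, a transposition symmetry is essential. The iteration used in those papers is replaced by a maximum principle, which we apply in each symmetry class separately.

\subsection{Symmetry classes}
Let $\cL$ and $\cL'$ be the spaces of scalar $L^2_{\rm loc}$ functions with $\psi(x+a_j)=\bar\omega\psi(x)$ and $\psi(x+a_j)=\omega\psi(x)$, respectively. Write $\check\psi(x)=\psi(-x)$. For each choice of sign, $D(\alpha)$ maps $(\check\psi,\pm i\psi)$ to $(P\psi,\mp i(P\psi)\check{\ })$, where
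\[
P\psi=2D_{\bar x}\check\psi\pm i\alpha U\psi,\qquad P:\cL\to\cL'.
\]
Decomposing under the rotation, we see that $D(\alpha)$ is unitarily equivalent to the sum of six operators $P_j:\cL_j\to\cL'_{j+1}$. Integration by parts gives $\int(P\psi)\psi'=\int\psi P\psi'$, that is,
\begin{equation}\label{eq:transp}
{}^tP_j=P_{2-j}.
\end{equation}
In particular, $D(\alpha)$ has a kernel in $\cH_2$ whenever it has one in $\cH_0$. All of this holds for smooth $U\in\cP\oplus i\cP$, that is, under the first two symmetries in \eqref{eq:sym}.

\subsection{A suitable tunneling potential}
\begin{prop}\label{prop:lift}
There are constants $s,\kappa$ with the following property. For every $M$ there is a $C_1$ such that, if $\|U\|_{C^s}\le M$, if $|\alpha|=R$ is large, and if
\[
F=\operatorname{span}_\R\{\psi_n;\ \mu_n\le C_1R\},\qquad\varrho=R^{-s-5},
\]
then for each of the six operators there is a $q_*\in F\oplus iF$ with $\|q_*\|\le\varrho$ and $\|P_j(U+q_*)^{-1}\|\le R^\kappa$.
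\end{prop}
\begin{proof}
By \eqref{eq:transp} we may take $j\in\{0,1\}$. By a limiting argument we may assume that $\alpha$ is not magic for $U$. For $q\in F\oplus iF$ with $\|q\|\le R\varrho$ we have $\|q\|_{C^s}\le1$ and $\|\alpha q\|_{L^\infty}\le1/2$. So the Grushin problem for $P_j(U)$ defines a holomorphic function $g(q)=\det E_{-+}$ on this ball, and $g(0)\ne0$.

1. Let $w(q)=R^a\log(\varrho^2-\|q\|^2)$, where $a$ will be chosen last. Let $q_*$ maximize $\log|g|+w$ on $\|q\|<\varrho$. Put $G_j=P_j(U+q_*)^{-1}$, extended by zero to the other rotation classes, and $\Gamma=\|G_j\|$. We may assume that $\Gamma$ exceeds any fixed power of $R$ that we need. Let $G_j^\flat$ be the part of $G_j$ corresponding to the singular values $\le1$ of $P_j(U+q_*)$. It has rank $\mO(R^2)$, and $\|G_j-G_j^\flat\|\le1$.

At $q_*$ we have $|\nabla w|=|\nabla\log|g||\le R^C\Gamma$, by \eqref{eq:gr}. Direct differentiation gives
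\[
\|\nabla^2w\|\le C\big(R^a\varrho^{-2}+\varrho^{-1}|\nabla w|+R^{-a}|\nabla w|^2\big).
\]
At a maximum, the real part of the holomorphic Hessian of $\log g$ is bounded above by $\|\nabla^2w\|$. Multiplying vectors by phases and polarizing, we see that the Hessian itself obeys such a bound.

By \eqref{eq:gr}, this Hessian evaluated at unit vectors $q,q'$ equals $\alpha^2\tr(\tilde Gq\tilde Gq')+\mO(R^C\Gamma)$, where $\tilde G=E_+E_{-+}^{-1}E_-$. The operator $\tilde G+G_j^\flat$ has norm $\le3$ and rank $\mO(R^2)$. Let $k(x,y)$ be the kernel of $G_j^\flat/\Gamma$, and put $k'(x,y)=k(y,x)$. We obtain
\begin{equation}\label{eq:hess}
\Gamma^2\Big|\iint (kk')(x,y)\,q'(x)q(y)\,dx\,dy\Big|\le R^C\big(R^a+\Gamma+R^{-a}\Gamma^2\big),
\end{equation}
with $C$ independent of $a$.

2. We claim that $\|kk'\|\ge R^{-C_2}$ with an absolute constant $C_2$. We know that $\|k\|\ge1$, and $|k|\le R^7$ by \eqref{eq:reg}. If $j=1$, then $k'=k$ and the claim is clear.

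Let $j=0$. Then $k'$ is the kernel of $G_2^\flat/\Gamma$. Let $f\in\cL_0'$ be smooth and vanish near $\Lambda$. By \eqref{eq:van}, $\psi=\wp^{-1}G_0(\wp f)\in\cL_2$ is bounded. Since $\wp$ is even and meromorphic, $P\psi=f$ off a finite set, hence everywhere. So $G_0\wp=\wp G_2$ on functions supported away from $\Lambda$.

Let $O$ be the complement of the $R^{-8}$-neighborhood of $\{0,\pm r_S\}$. Then $\|k\|_{L^2(O\times O)}\ge1/2$, and $|\wp|^{\pm1}\le R^{17}$ on $O$. Replacing $G_0,G_2$ by $G_0^\flat,G_2^\flat$ in the identity above gives
\[
\|k(x,y)\wp(y)-\wp(x)k'(x,y)\|_{L^2(O\times O)}\le R^{19}/\Gamma.
\]
Thus $\iint|kk'|\ge R^{-35}$ once $\Gamma$ exceeds a fixed power of $R$. This proves the claim.

3. As a function of $x$, $k$ lies in $\cL_j$ and $k'$ in $\cL_{2-j}$. Hence $\overline{kk'}$ lies in $\cP\oplus i\cP$, and by symmetry the same holds in $y$. Choose $s$ so large that, by \eqref{eq:reg}, $kk'$ has frequencies $\le2C_*R$ in each variable up to an error $\mO(R^{-C_2-1})$. Put $C_1=2C_*$. Since $\dim F=\mO(R^2)$, the integral in \eqref{eq:hess} has modulus $\ge R^{-C_2-3}$ for some basis vectors $q,q'$ of $F$. For $a>C+C_2+4$ this yields $\Gamma\le R^\kappa$.
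\end{proof}

\subsection{A probabilistic bound on the squeezing}
\begin{prop}\label{prop:most}
In Proposition \ref{prop:lift} assume also that $n(\alpha,2)\le MR$. There is a $C_3=C_3(M)$ such that for $0<\delta\le R^{-C_3}$ the potential $U+q$ satisfies $S(\alpha)\le C_3R\log(1/\delta)$, for all $q$ in the ball $B_F(0,\delta)$ outside a set of relative volume $6R^{-2}$.
\end{prop}
\begin{proof}
Fix one of the six operators and expand $g=\sum g_k$ in homogeneous polynomials. Since $|g|\le e^{MR}$, we have $|g_k(q)|\le e^{MR}(\|q\|/R\varrho)^k$. On the other hand $|g(q_*)|\ge R^{-\kappa MR}$, by \eqref{eq:gr}. So $|g_k(q_*)|\ge R^{-d}$ for some $k\le d:=\lceil(\kappa+1)MR\rceil$.

Let $p=\sum_{k\le2d}g_k$. By Cauchy's inequality, $\sup|p|\ge(\delta/2R)^d$ on the complex ball of radius $\delta/2$. Bernstein's inequality on the lines $t\mapsto q'+tq''$, with $q',q''\in F$, then gives $\sup|p|\ge3^{-2d}(\delta/2R)^d$ on $B_F(0,\delta)$.

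The Remez inequality of \cite{BG73} states that $\sup_B|p|\le(4n|B|/|A|)^{\deg p}\sup_A|p|$ for a measurable subset $A$ of a convex body $B\subset\R^n$. It follows that $|p|\ge\delta^dR^{-Cd}$ on $B_F(0,\delta)$, outside a set of relative volume $R^{-2}$. On that ball $|g-p|\le2e^{MR}(\delta/\varrho)^{2d}$, which is much smaller if $C_3$ is large. We conclude by \eqref{eq:grS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mathcal G_M$ be the set of potentials with $\|U\|_{C^s}\le M$ and $\int_X|U|^{-1/2}\le M$. Integrating in $\gamma_1$ first, we find $\mathbb E|U(x)|^{-1/2}\le C|U_{\rm BM}(x)|^{-1/2}$. This is integrable, since the zeros of $U_{\rm BM}$ are non-degenerate by \eqref{eq:AB} below. So almost surely $U\in\mathcal G_M$ for some $M$.

Fix $M$ and let $|\alpha|=R$. By \eqref{eq:n}, Proposition \ref{prop:most} applies, with uniform constants, to every potential within $C^s$-distance $1/R$ of $\mathcal G_M$. Take
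\[
\delta=R^{-C_3-s-5}\min\Big(1,\min_{\mu_n\le C_1R}\sigma_n\Big).
\]
Then $\log(1/\delta)=o(R)$. Let $q$ be uniformly distributed in $B_F(0,\delta)$ and independent of $U$. Adding $q$ shifts $(\gamma_n)$ by a vector of length $\le R^{-2}$. So the laws of $U$ and $U+q$ differ by at most $R^{-2}$ in total variation. Conditioning on $U$ and applying Proposition \ref{prop:most}, we get
\[
\mathbb P\big(U\in\mathcal G_M,\ S(\alpha)>C_3R\log(1/\delta)\big)\le7R^{-2}.
\]
By the Borel--Cantelli lemma, almost surely $S(n\beta)=o(n^2)$ as $\mathbb N\ni n\to\infty$, for all $\beta\in\mathbb Q[i]\setminus\{0\}$.

Now use Theorem \ref{thm4} and compactness of subharmonic functions. Every limit $\varphi$ of a subsequence of $\varphi_{j,n}$ satisfies $\varphi\le W|\beta|^2/12\pi$, with equality on a dense set. By upper semicontinuity equality holds everywhere. Taking Laplacians, we see that $R^{-2}\sum m_j(\alpha)\delta_{\alpha/R}$ converges vaguely to $W/6\pi^2$ times Lebesgue measure. This holds along integers $R$, hence along real $R$. Summing over $j$ gives \eqref{eq:weyl}.
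\end{proof}

\section{The Bistritzer--MacDonald potential}\label{sec:BM}
From now on $U=U_{\rm BM}$. For real and for imaginary $\alpha$, the operator $D(\alpha)$ has an antilinear mirror symmetry. We show that it forces quasimodes in $\cH_0$ to be small on certain segments, and that this limits $S_0$.

\subsection{Formulas for the potential}
For $(z,w)\in\C^2$ put $P=\frac{i\sqrt3}4(z+w)$ and $Q=\frac34(z-w)$. Then
\begin{equation}\label{eq:AB}
\begin{gathered}
U=-e^{-Q/3}A,\qquad U_-=-e^{Q/3}B,\\
A=2\cosh(P+\tfrac{i\pi}3)-e^Q,\qquad B=2\cosh(P-\tfrac{i\pi}3)-e^{-Q},\\
V=AB=2\cosh2P-2\cosh P\cosh Q+2i\sqrt3\sinh P\sinh Q.
\end{gathered}
\end{equation}
At $(x,\bar x)$ we have $P=ip$ and $Q=iq$, with $p=\frac{\sqrt3}2x_1$ and $q=\frac32x_2$. Let
\[
T=\{3|p|\le q\le\pi\}.
\]
This is the triangle with vertices $0$, $x_S=r_Se^{i\pi/3}$ and $-\bar x_S$. We call $\{q=\pi\}$ its \emph{top} and the other two edges its \emph{sides}. The six rotations of $T$ form a hexagon, which is a fundamental domain of $\Lambda$.

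\begin{lem}\label{lem:good}
We have $V(z,w)\notin\,]-\infty,0]$ in each of the following cases.
\begin{enumerate}
\item[(i)] $z=x\in T$ and $w=\bar x-i\tau$ with $\tau\in\R$, unless $\tau=0$ and $x$ is a vertex.
\item[(ii)] $z=re^{i\pi/3}$ and $w=(2r_S-r)e^{-i\pi/3}-i\tau$ with $|r|\le r_S$ and $\tau\ge0$, unless $(r,\tau)=(r_S,0)$.
\end{enumerate}
Moreover $V(x_S,\bar x_S-i\tau)=\frac92i\tau+\mO(|\tau|^2)$ for small complex $\tau$.
\end{lem}
\begin{proof}
Put $\xi=\sqrt3\tau/4$.

(i) Here $P=\xi+ip$ and $Q=i\vartheta$, where $\vartheta=q+\sqrt3\xi$. If $p=0$, then $V=|A|^2$, which vanishes only for $\xi=q=0$. Let $p\ne0$. Then $\Ima V=2I\sin p\cosh\xi$, where
\[
I=\sinh\xi\,\Big(4\cos p-\frac{\cos\vartheta}{\cosh\xi}\Big)-\sqrt3\sin\vartheta.
\]
The bracket is $\ge\max(1,3-2p^2)$. So $I\neq0$ if $|\xi|\ge\sqrt3$, and we may assume $|\xi|<\sqrt3$.
\begin{itemize}
\item If $\xi<0\le\vartheta$, then $I<0$.
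\item If $\xi<0$ and $\vartheta<0$, then $I<-|\xi|(3-2p^2)+\sqrt3|\vartheta|\le\sqrt3(2p^2-q)\le0$.
\item If $\xi=0$, then $I\ne0$ except on the top. There $V=2\cos2p+2\cos p$, which is positive off the vertices.
\item If $\xi>0$ and $\vartheta\ge\pi$, then $\vartheta<2\pi$ and $I>0$.
\end{itemize}
In the remaining case $\xi>0$ and $\vartheta<\pi$. Put $\gamma=q/3\ge|p|$ and
\[
g(\xi)=-\Ima(e^{-i(\gamma+\pi/3)}A)=e^\xi\sin(\gamma-p)+e^{-\xi}\sin(\gamma+p+\tfrac{2\pi}3)+\sin(2\gamma+\sqrt3\xi-\tfrac\pi3).
\]
Then
\begin{gather*}
g(0)=2\sin(\gamma+\tfrac\pi3)\big(\cos(p+\tfrac\pi3)-\cos(\gamma+\tfrac\pi3)\big)\ge0,\\
(e^\xi g)'=2e^{2\xi}\sin(\gamma-p)+2e^\xi\sin(2\gamma+\sqrt3\xi)>0.
\end{gather*}
So $e^{-i(\gamma+\pi/3)}A$ lies in the open lower half plane. Since $B(p)=\overline{A(-p)}$, the number $e^{i(\gamma+\pi/3)}B$ lies in the open upper half plane. Their product is not in $]-\infty,0]$.

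(ii) Put $a=\frac34(r_S-r)$ and $\mu=e^{-2a}\le1$. Then $P=a+\xi+\frac{i\pi}3$ and $Q=-a+i\pi+i\sqrt3\xi$. Hence $A=\omega e^{a+\xi}A'$ and $B=e^{a+\xi}B'$, where
\[
A'=1+\mu(\omega e^{-2\xi}+\bar\omega e^{-\xi+i\sqrt3\xi}),\qquad B'=1+\mu e^{-2\xi}+e^{-\xi-i\sqrt3\xi}.
\]
This gives the expansion at $x_S$. It remains to check that $-\frac{5\pi}3<\arg A'+\arg B'<\frac\pi3$.

For $\xi=0$ both factors are positive. For $0<\sqrt3\xi\le\pi$ we have $-\frac\pi2<\arg B'\le0$. In this range $\Ima A'<0$ if $\sqrt3\xi\le\frac\pi3$. Otherwise $|A'-1|\le e^{-\xi}+e^{-2\xi}<0.85<\sin\frac\pi3$. For $\sqrt3\xi\ge\pi$ both factors are within $1/5$ of $1$.
\end{proof}

Let $\lambda=\lambda_1+i\lambda_2$ be the square root of $V$ on $T$ with $\lambda_1\ge0$. The function
\[
b_\theta=|2\Ima(e^{i\theta}\partial_x\sqrt V)|
\]
is defined on $X\setminus V^{-1}(0)$, and it is invariant under rotation by $\pi/3$.

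\begin{lem}\label{lem:b}
We have $b_\theta\le3$. The vector field $\mathbf F=(-\lambda_2,\lambda_1)$ on $T$ is tangent to the sides, and $\operatorname{div}\mathbf F=b_0$. Furthermore,
\[
\int_Xb_{\pi/2}\,dx=8\sqrt3\log(2+\sqrt3)-16<9/4.
\]
\end{lem}
\begin{proof}
1. Let $c_k=\sum_j\omega^{jk}e^{(x\bar\omega^j-\bar x\omega^j)/2}$. Then $|c_1|=|U|$, $|c_2|=|U_-|$ and $|\partial_xU|=|\partial_xU_-|=|c_0|/2$. The exponentials have modulus one, so $\sum|c_k|^2=9$ and $\sum c_k\bar c_{k+1}=0$. The last relation gives $|c_0|\,\big||c_1|-|c_2|\big|\le|V|$. Therefore
\[
4|\partial_xV|^2\le|c_0|^2(|c_1|+|c_2|)^2\le|V|(|V|+4|c_0|^2)\le36|V|,
\]
and $b_\theta\le3$.

2. We have $\operatorname{div}\mathbf F=-2\Ima\partial_x\lambda$ and $\operatorname{curl}\mathbf F=2\Rea\partial_x\lambda$. From \eqref{eq:AB},
\begin{align*}
V&=2\cos2p-2\cos p\cos q-2i\sqrt3\sin p\sin q,\\
\partial_xV&=-\sqrt3\sin p\,(2\cos p+\cos q)-3i\cos p\sin q,\\
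\Ima\big((\partial_xV)^2\bar V\big)&=6\sqrt3\sin p\sin q\,(\cos q-\cos p)(\cos q-\cos3p).
\end{align*}
The first line shows that $\lambda_2\sin p\le0$ on $T$. The second then gives
\[
|V|\operatorname{div}\mathbf F=3\lambda_1\cos p\sin q-\sqrt3\lambda_2\sin p\,(2\cos p+\cos q)\ge0.
\]
On the side $x=re^{i\pi/3}$ we have $V=e^{-i\pi/3}(2\cos t-2\cos2t)$, with $t=\sqrt3r/2$. So there $\mathbf F=|\lambda|x/|x|$. The same holds on the other side and on $p=0$. On the top, $\mathbf F$ is normal to the edge.

3. By the third line, $\operatorname{curl}\mathbf F$ has constant sign in each half of $T$. Stokes' theorem gives
\begin{align*}
\frac1{12}\int_Xb_{\pi/2}&=\Big|\int_0^{2\pi/3}2\sin\frac{3y}4\,dy-\frac2{\sqrt3}\int_0^{2\pi/3}\sqrt{2\cos t-2\cos2t}\,dt\Big|\\
&=\frac83-\Big(4-\frac2{\sqrt3}\log(2+\sqrt3)\Big),
\end{align*}
where the second integral is computed by substituting $2\cos(t/2)$. Numerically, $\int_Xb_{\pi/2}=2.248\ldots$.
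\end{proof}

\subsection{Squeezing and an obstacle problem}
Fix $\theta$, and put $\alpha=Re^{i\theta}$, $D=D(\alpha)$ and $b=b_\theta$. For $s>0$ let $\cV_s\subset\cH_0$ be the span of the singular vectors with singular values $\le e^{-2sR}$. Then
\begin{equation}\label{eq:layer}
S_0(\alpha)=2R\int_0^\infty\dim\cV_s\,ds.
\end{equation}
We will use the following consequence of the Weyl law for strong magnetic fields \cite{De85,CdV86}. Let $O\Subset\C$ be open with smooth boundary, let $a\in C^\infty(\overline O)$, and let $\eta>0$. Then there is a $c>0$ such that, for large $R$,
\begin{equation}\label{eq:dem}
\|(2D_{\bar x}+R\diag(a,-a))v\|^2\ge cR\|v\|^2
\end{equation}
on a subspace of $H_0^1(O;\C^2)$ of codimension at most $R(\eta+\frac1{2\pi}\int_O|2\Ima\partial_xa|)$. The idea of localizing such a bound to the contact set of an envelope is taken from the theory of Bergman kernels \cite{Be09}.

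\begin{prop}\label{prop:obs}
Let $K_0\subset K\subset X$ be finite unions of closed segments, such that $K_0$ cuts $X$ into convex polygons. Let $\kappa\ge0$ be continuous on $K$ and vanish on $K_0$. Assume that for each $s>0$, uniformly for $u\in\cV_s$ with $\|u\|=1$,
\begin{equation}\label{eq:hyp}
|u|\le e^{R(\kappa-s+o(1))}\quad\text{on }K.
\end{equation}
Then $\limsup R^{-2}S_0(Re^{i\theta})\le\cE/6\pi$, where
\[
\cE=\sup\Big\{\int_X(2bv-|\nabla v|^2)\,dx;\ v\in H^1(X),\ v\ge0,\ v|_K\le\kappa\Big\}.
\]
\end{prop}
\begin{proof}
1. Let $\cE(s)$ be the maximum of the concave functional $\int(2b\min(v,s)-|\nabla v|^2)$ over $\mathcal K=\{v\in H^1(X);\ v|_K\le\kappa\}$. Replacing $v$ by $v_+$ does not decrease it. So, by Poincar\'e's inequality, there is a maximizer $v\ge0$. It vanishes on $K_0$, and $0\le\cE(s)\le\cE$.

The optimality condition provides a function $0\le\vartheta\le1$, equal to $1$ on $\{v<s\}$ and to $0$ on $\{v>s\}$, such that
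\begin{equation}\label{eq:vi}
\int b\vartheta(v'-v)\le\int\nabla v\cdot\nabla(v'-v),\qquad v'\in\mathcal K.
\end{equation}
Off $K$ we get $-\Delta v=b\vartheta$. So there $v$ is in $H^2_{\rm loc}$ and continuous, and $b\vartheta=0$ almost everywhere on $\{v=s\}$. The set $Z=K\cup V^{-1}(0)\cup\{v\ge s\}$ is closed, and $\int_Zb=\int b(1-\vartheta)$.

Using $\min(v',s')\le\vartheta v'+(1-\vartheta)s'$ and \eqref{eq:vi}, we find $\cE(s')\le\cE(s)+2(s'-s)\int_Zb$. Hence $\cE(s)$ is concave, and
\begin{equation}\label{eq:der}
2\int_Zb=\cE'(s)\quad\text{for almost all }s.
\end{equation}

2. Let $u\in\cV_s$ with $\|u\|=1$. Away from $V^{-1}(0)$, pass to a local frame of unit eigenvectors of $\cU$. Then $D$ becomes $2D_{\bar x}+\alpha\diag(\sqrt V,-\sqrt V)+M$, with $M$ independent of $R$. There is a unique off-diagonal $Y$ such that conjugation by $1+Y/\alpha$ reduces the off-diagonal part of $M$ to $\mO(1/R)$. Let $u^\sharp$ be $u$ in this corrected frame. The length $|u^\sharp|$ does not depend on the choice of eigenvectors, and it is locally comparable to $|u|$.

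The vector $\tilde u=(u^\sharp,e^{-sR})\in\C^3$ solves a system $\partial_{\bar x}\tilde u=\mathbf C\tilde u$. The third column of $\mathbf C$ carries the term $e^{sR}Du$, which is exponentially small in $C^1$ by \eqref{eq:reg}. Put $\mathbf B=\partial_x\mathbf C+(\partial_x\mathbf C)^*+[\mathbf C^*,\mathbf C]$ and $\tilde u'=\partial_x\tilde u+\mathbf C^*\tilde u$. Then
\[
\partial_x|\tilde u|^2=\langle\tilde u'|\tilde u\rangle,\qquad \partial_x\partial_{\bar x}|\tilde u|^2=|\tilde u'|^2+\langle\mathbf B\tilde u|\tilde u\rangle.
\]
It follows that $\Delta\log|\tilde u|\ge-2\|\mathbf B\|=-Rb+\mO(1)$. So $y=s+R^{-1}\log|\tilde u|$ satisfies
\begin{equation}\label{eq:y}
-\Delta y\le b+o(1),\qquad y\le s+o(1),\qquad y|_K\le\kappa+o(1),
\end{equation}
uniformly in $u$ and locally uniformly on $X\setminus V^{-1}(0)$.

3. Let $G\ge1$ be smooth on $X\setminus V^{-1}(0)$ and equal to $-\log\dist(\cdot,V^{-1}(0))$ near $V^{-1}(0)$. Fix $\eta>0$. Put $\psi=(y-\eta G-v)_+$ where $\eta G\le s+2$, and $\psi=0$ elsewhere. For large $R$ we have $v+\psi\in\mathcal K$ and $\psi|_{K_0}=0$, and $v<s$ wherever $\psi>0$.

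Thus \eqref{eq:vi} and \eqref{eq:y} give $\int|\nabla\psi|^2\le C\eta\int\psi$, whence $\|\psi\|\le C\eta$. Since $\eta$ is arbitrary and $\Delta y\ge-4$, the mean value inequality gives $y\le v+o(1)$ locally uniformly off $K\cup V^{-1}(0)$. Consequently $u$ is exponentially small on compact subsets of $X\setminus Z$. As $|u|$ is invariant under rotation by $\omega$, the same holds with $Z$ replaced by $Z'=Z\cap\omega Z\cap\bar\omega Z$.

4. Let $Z_0$ be the union of the edges of the six rotations of $T$. Choose $\omega$-invariant cutoffs with $\chi_1+\chi_2=1$ near $Z'$, as follows: $\chi_1$ is supported within distance $\delta$ of $Z_0$, and $\chi_2$ is supported within distance $\delta$ of $Z'$ and away from $Z_0$. For $u\in\cV_s$ we have $\|D\chi_ku\|\le C_\delta\|u\|$.

Apply Lemma \ref{lem:count} with $\tau=R^{1/3}$ to $\chi_1u$. Since $|U|^{-1/2}\in L^1$, this costs $o_\delta(1)R$ linear conditions, where $o_\delta(1)\to0$ as $\delta\to0$. The function $\chi_2u$ is determined by its restriction to two of the six triangles. There we diagonalize $\cU$ and apply \eqref{eq:dem}.

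We obtain $\|\chi_1u\|+\|\chi_2u\|=o(1)\|u\|$ on a subspace of $\cV_s$ of codimension at most $R(\frac1{6\pi}\int_Zb+o_\delta(1))$. By step 3 this subspace is trivial. Hence
\begin{equation}\label{eq:dim}
\limsup_{R\to\infty}R^{-1}\dim\cV_s\le\frac1{6\pi}\int_Zb.
\end{equation}

5. By \eqref{eq:ode} there is a matrix $\Phi(x)$ with $D\Phi=0$ and $\Phi^{\pm1}=\mO(e^{CR})$ on bounded sets. We have $2D_{\bar x}(\Phi^{-1}u)=\Phi^{-1}Du$. In each polygon, subtract a Cauchy transform of the right hand side and use the maximum principle. This gives $\sup|u|\le e^{CR}(\sup_{K_0}|u|+\sup|Du|)$. So there is an $s_0$ such that $\cV_{s_0}=\{0\}$ for large $R$.

By \eqref{eq:n}, $\dim\cV_s\le CR$. We may therefore apply the reverse Fatou lemma in \eqref{eq:layer}, and conclude by \eqref{eq:der} and \eqref{eq:dim}.
\end{proof}

To verify \eqref{eq:hyp} it is enough to show that, for $u\in\cV_s$ with $\|u\|\le1$,
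\begin{equation}\label{eq:hyp2}
\int_Ke^{-2R\kappa}|u|^2\,\frac{|dx|}{|\wp|}\le e^{-2sR+o(R)}.
\end{equation}
Indeed, $1/|\wp|\ge c\dist(x,\Lambda)^2$. By \eqref{eq:reg} and interpolation on short segments, an exponentially small $L^2$ bound for $u$ implies the same bound in $C^1$, up to a factor $e^{o(R)}$. Near a point $a\in\Lambda$ we apply this to $(x-a)u$ instead.

\subsection{Imaginary parameters}
\begin{prop}\label{prop:im}
We have $\limsup R^{-2}S_0(iR)\le\frac1{6\pi}\cdot\frac94$.
\end{prop}
\begin{proof}
The map $\Theta u(x)=J\overline{u(-\bar x)}$ commutes with $D(iR)$ and preserves $\cH_0$. Let $u\in\cV_s$ with $\|u\|\le1$. The form $(u\wedge\Theta u)\,dx/\wp$ is Lipschitz by \eqref{eq:van}. It is invariant under $x\mapsto\omega x-a_1$, which permutes the oriented edges of the triangle with vertices $0,-a_1,a_0$. On the edge $[0,a_0]$ we have $u\wedge\Theta u=|u|^2$ and $\wp<0$. Stokes' theorem, \eqref{eq:wr} and \eqref{eq:reg} give
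\[
\int_{[0,a_0]}|u|^2\,\frac{|dx|}{|\wp|}\le R^Ce^{-2sR}.
\]
So \eqref{eq:hyp2} holds with $\kappa=0$ and $K=K_0=\bigcup_j[0,a_j]$. This set cuts $X$ into two equilateral triangles of side $4\pi/3$. Their lowest Dirichlet eigenvalue is $\frac{16\pi^2}3(\frac{4\pi}3)^{-2}=3$. By Lemma \ref{lem:b},
\[
\cE\le\frac13\int b_{\pi/2}^2\le\int b_{\pi/2}<\frac94.\qedhere
\]
\end{proof}

\subsection{Two exact solutions}
For real $\alpha=R$ we replace $u\wedge\Theta u$ by a quadratic form built from two exact solutions, in the spirit of the multiplier method \cite{Fr58}. Define
\[
\fh(\ell)=\Rea(\bar\ell_1\ell_2),\qquad\fh'(\ell)=\Rea(\omega\bar\ell_1\ell_2),\qquad \hat\ell=\ell/|\ell|.
\]

\begin{lem}\label{lem:ell}
For large $R$ there are solutions $\ell_\pm$ of $D(R)\ell=0$ near $T$ such that, uniformly,
\begin{enumerate}
\item[(a)] $|\hat\ell_+\wedge\hat\ell_-|\ge e^{-o(R)}$ on $T$;
\item[(b)] $\pm\fh'(\hat\ell_\pm)\ge e^{-o(R)}$ on the top;
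\item[(c)] $\mp\fh(\hat\ell_\pm)>0$ on the sides, and there $\mp\fh(\hat\ell_\pm)\ge\exp(-2.2R|x|^{1/2}-o(R))$ if $|x|\le1/5$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Let $|z|<3$, and let $\lambda$ denote the principal square root of $V$. Fix a large $L$. Let $\ell_+(z,w)$ solve \eqref{eq:ode} with $\ell_+=(1,\lambda/U)$ at $w=-z-iL$. Put $\ell_-(z,w)=J\ell_+(-z,-w)$, which also solves \eqref{eq:ode}. The solutions in the lemma are $\ell_\pm(x,\bar x)$. The symmetry $\ell\mapsto(\bar\ell_2,\bar\ell_1)(-\bar z,-\bar w)$ preserves the equation, the lines $\C\ell_\pm$ and the forms $\fh,\fh'$. So we may assume $x_1\ge0$.

Along a vertical line $w=w_0-i\tau$ the equation reads $\partial_\tau\ell=-\frac R2\cU\ell$. Call the half line $\pm\tau\ge0$ \emph{good} if $|\Ima P|<2\pi/5$ and $V\notin\,]-\infty,0]$ on it. In this strip $V=e^{\pm2P}(1+o(1))$ as $\pm\Rea P\to\infty$. So being good is an open condition on $(z,w_0)$. Also, for large $L$, the initial point can be joined to a good half line $\tau\ge0$ by an almost vertical segment, to which Lemma \ref{lem:ode}(i) applies as well. Therefore, locally uniformly,
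\begin{equation}\label{eq:conv}
\C\ell_\pm(z,w_0)\longrightarrow\C(1,\pm\lambda/U)\quad\text{if the half line }\pm\tau\ge0\text{ is good}.
\end{equation}
Away from the vertices, (a) now follows from Lemma \ref{lem:good}(i). So does (b), because on the top $A,B>0$ and $U=\omega A$.

2. We turn to the vertex $x_S$. Fix a small $\varepsilon>0$ and let $w_0=\bar x_S-\varepsilon$. For small $\tau$ we have $V(x_S,w_0-i\tau)=\frac92(\varepsilon+i\tau)(1+\mO(\varepsilon+|\tau|))$. By this and Lemma \ref{lem:good}(i), both half lines are good for $z=x_S$, hence for $z=x$ nearby. So $\hat\ell_\pm(x,w_0)$ are uniformly transversal. The propagator from $w_0$ to $\bar x$ and its inverse have norm $\le e^{C\varepsilon R}$. Since $\varepsilon$ is arbitrary, this gives (a) near $x_S$.

If $\Ima z=-\Ima w=2\pi/3$, then $A$ and $B$ are real, $U\in\omega\R$ and $U_-\in\bar\omega\R$. It follows from \eqref{eq:ode} that $\fh'(\ell)$ does not depend on $\Rea w$. For $x$ on the top near $x_S$, we have $V>0$ and $B>0$ at $(x,w_0)$, so $A>0$. This gives (b).

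3. Near the vertex $0$, with $w=\bar x-i\tau$, Taylor expansion gives
\[
U=\tfrac32x-\tfrac38\tau^2+o(|x|+\tau^2),\qquad U_-=-\tfrac32x-\tfrac38\tau^2+o(|x|+\tau^2).
\]
For $x\in T$ and $|x|,|\tau|\le\varepsilon$ we get $\Rea(\bar\omega U)\ge0$ and $\Rea(\omega U_-)\ge0$. Hence
\[
\partial_\tau\fh'(\ell)=-\tfrac R2\big(\Rea(\bar\omega U)|\ell_2|^2+\Rea(\omega U_-)|\ell_1|^2\big)\le0.
\]
Let $|x|\ll\varepsilon^2$. By \eqref{eq:conv}, the line $\C\ell_\pm$ is close to $\C(1,\mp1)$ at $\tau=\pm\varepsilon$. So $\fh'(\ell_-)<0$ at $\tau=-\varepsilon$, and therefore also at $\tau=\varepsilon$. At that point $\fh'(\hat\ell_+)\ge1/8$, so the two lines are uniformly transversal. Propagating back to $\tau=0$ completes the proof of (a).

4. Let $z=re^{i\pi/3}$ and $w=\rho e^{-i\pi/3}$, with $r,\rho$ real and $|r|\le r_S$. The equation becomes $\partial_\rho\ell=\frac{iR}2\cU(-r,-\rho)\ell$. The matrix $\cU(-r,-\rho)$ is real, so $\fh(\ell)$ does not depend on $\rho$.

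Put $\rho_0=2r_S-r$, except for $r$ very close to $r_S$, where we put $\rho_0=r_S+\varepsilon$. The half line $\tau\ge0$ from $w_0=\rho_0e^{-i\pi/3}$ is good by Lemma \ref{lem:good}(ii). In the exceptional case we also use the expansion at $x_S$, which shows that near $w_0$ the argument of $V$ is close to the interval $[\frac\pi2,\frac{2\pi}3]$.

At $w_0$ we have $\arg V=2\pi/3$ and $U_-\in-e^{i\pi/3}\R_+$. So $\lambda/U=U_-/\lambda<0$, and $\fh(\hat\ell_+)\le-c$ there by \eqref{eq:conv}. Hence $\fh(\ell_+)<0$ at $\rho=r$. We have allowed $r<0$, and $\fh(J\ell)=-\fh(\ell)$, so we also get $\fh(\ell_-)>0$.

5. Let $|r|\le1/5$. By Lemma \ref{lem:ode}(ii), between $\rho_0$ and $r$ the length $|\ell_+|$ grows at most by a factor $e^{R\Xi+o(R)}$, where
\[
\Xi=\frac12\int_r^{\rho_0}\sqrt{(-V(r,\rho))_+}\,d\rho=\frac2{\sqrt3}\int_{\sqrt3r/2}^{2\pi/3}\sqrt{(-V)_+}\,dt,\qquad t=\tfrac{\sqrt3}4(r+\rho).
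\]
By \eqref{eq:AB},
\[
V(r,\rho)=(e^{3r/2}-g(t))(e^{-3r/2}-g(-t)),\qquad g(t)=2e^{\sqrt3t}\cos(t+\tfrac\pi3).
\]
We have $g'=-4e^{\sqrt3t}\sin t$, $g(0)=1$, $g(\frac\pi6)=0$ and $0<g(-\frac\pi6)<0.7<e^{-0.3}$. Thus $V>0$ for $\frac\pi6\le t\le\frac{2\pi}3$. For $|t|\le\frac\pi6$ we have $0\le g(\pm t)\le1$, so $-V\le e^{3|r|/2}-1\le1.75|r|$. Therefore
\[
\Xi\le\frac2{\sqrt3}\Big(\frac\pi6+\frac{\sqrt3}{10}\Big)\sqrt{1.75|r|}\le1.1|r|^{1/2}.
\]
Since $\fh(\ell_+)$ is conserved, (c) follows.
\end{proof}

\subsection{Real parameters}
\begin{prop}\label{prop:re}
We have $\limsup R^{-2}S_0(R)\le\frac1{6\pi}(W-\frac52)$.
\end{prop}
\begin{proof}
1. The antiunitary involution $u\mapsto\diag(1,-1)\overline{u(\bar x)}$ anticommutes with $D(R)$ and preserves $\cH_0$, so it preserves $\cV_s$. It is enough to prove \eqref{eq:hyp2} for its fixed vectors $u$. By the rotation and translation symmetries, such a $u$ takes values in $\R\times i\R$ on the sides of $T$, and in $\diag(\bar\omega,\omega)(\R\times i\R)$ on the top. Put
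\[
f=\frac{(u\wedge\ell_+)(u\wedge\ell_-)}{\ell_+\wedge\ell_-}.
\]
For $u\in\R\times i\R$ we have the algebraic identity
\[
\Rea f=\frac{\fh(\hat\ell_+)|u\wedge\hat\ell_-|^2-\fh(\hat\ell_-)|u\wedge\hat\ell_+|^2}{|\hat\ell_+\wedge\hat\ell_-|^2}.
\]
On the top the same identity holds with $\fh'$ in place of $\fh$. By Lemma \ref{lem:ell}, $\Rea f\le0$ on the sides and $\Rea f\ge0$ on the top. Moreover $|\Rea f|\ge\frac12\min_\pm|\fh(\hat\ell_\pm)|\,|u|^2$ on the sides, and similarly on the top.

The form $dx/\wp$ is invariant under $\Lambda$ and under rotation by $\omega$. The function $\wp$ is positive on $]-r_S,r_S[$. It is negative on $]r_S,2r_S[$, and the top is a lattice translate of this segment. So on the positively oriented boundary of $T$ the form $dx/\wp$ is real, negative on the sides and positive on the top. These are the signs of $\Rea f$, which is why we work in $\cH_0$.

The function $f/\wp$ is Lipschitz on $T$, by \eqref{eq:van}. Stokes' theorem, \eqref{eq:wr}, Lemma \ref{lem:ell}(a) and \eqref{eq:reg} give
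\[
\int_{\partial T}|\Rea f|\,\frac{|dx|}{|\wp|}=\Rea\int_{\partial T}\frac{f\,dx}\wp\le e^{o(R)}\int_T\frac{|u||Du|}{|\wp|}\le e^{-2sR+o(R)}.
\]
Let $K_0$ be the boundary of the hexagon. Let $K$ be its union with the six segments $e^{ik\pi/3}[0,\frac15]$, and put $\kappa=1.1|x|^{1/2}$ on these segments. By Lemma \ref{lem:ell}(b), (c) and rotation symmetry, \eqref{eq:hyp2} holds.

2. It remains to bound $\cE$. Let $v\ge0$ with $v|_K\le\kappa$. Then $v=0$ on the top, and Lemma \ref{lem:b} gives
\[
\int_T(2b_0v-|\nabla v|^2)=\int_T|V|-\int_T|\mathbf F+\nabla v|^2.
\]
Consider the vertical segment from a point of a side with $|x|=r\le1/5$ to the top. Its length is $\le2\pi/3$, and $|p|=\sqrt3r/4$ on it. Since $\lambda_1^2\ge\Rea V\ge4\cos p\sin^2(q/2)-3p^2$, we have
\[
\int(\lambda_1+\partial_{x_2}v)\,dx_2\ge\frac83\sqrt{\cos p}\,\cos\frac{3p}2-\frac\pi2r-1.1\sqrt r\ge2.6-1.6r-1.1\sqrt r.
\]
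The right hand side is positive on $[0,\frac15]$, and its mean there exceeds $2.1$. These segments fill the part $|x_1|\le\frac1{10}$ of $T$. By the Cauchy--Schwarz inequality,
\[
\int_T|\mathbf F+\nabla v|^2\ge\frac3{2\pi}\cdot\frac15\cdot2.1^2>\frac5{12}.
\]
The same argument applies in each of the six triangles. So $\cE\le W-5/2$, and Proposition \ref{prop:obs} gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
The upper bound follows from \eqref{eq:sum}. Let $N_0(R)=\sum_{|\alpha|\le R}m_0(\alpha)$, and suppose that $N_0(R_n')=o(R_n'^2)$ along some sequence $R_n'\to\infty$. Choose $R_n\to\infty$ such that $R_n'/R_n\to\infty$ and $N_0(R_n')=o(R_n^2)$. The functions $\varphi_n=\varphi_{0,R_n}$ of Theorem \ref{thm4} then satisfy $\Delta\varphi_n\to0$ on every compact set. By Propositions \ref{prop:im} and \ref{prop:re},
\begin{equation}\label{eq:final}
\liminf_{n\to\infty}\big(\varphi_n(1)+\varphi_n(i)\big)\ge\frac W{6\pi}-\frac1{6\pi}\Big(W-\frac52+\frac94\Big)=\frac1{24\pi}.
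\end{equation}
Also $\varphi_n(0)\to0$ and $\varphi_n\le W|\beta|^2/12\pi+o(1)$. By compactness of subharmonic functions, a subsequence converges to a harmonic function $\varphi$ on $\C$ with $\varphi(0)=0$ and $\varphi\le W|\beta|^2/12\pi$. Such a function equals $\Rea(c\beta^2)$ for some $c\in\C$. So $\varphi(1)+\varphi(i)=0$, which contradicts \eqref{eq:final}.

Hence $\liminf N_0(R)/R^2>0$. By \eqref{eq:transp}, the kernel of $D(\alpha)$ has dimension at least two at each parameter counted by $N_0$. \qed

\appendix
\section{Differential equations with a large parameter}
Part (i) below is the classical method of progressive paths, see \cite[Chapter 6]{Ol74}.

\begin{lem}\label{lem:ode}
Let $M(t)$, $0\le t\le1$, be a piecewise $C^1$ family of traceless $2\times2$ matrices with eigenvalues $\pm\nu(t)$. Let $\ell\ne0$ solve $\ell'=RM\ell$. The following statements hold as $R\to\infty$, uniformly for $M$ in compact families.
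\begin{enumerate}
\item[(i)] Assume that $\Rea\nu\ge c>0$, that the eigenlines are continuous, and that $\ell(0)$ lies on the eigenline of $\nu(0)$. Then $\C\ell(t)$ is within $\mO(1/R)$ of the eigenline of $\nu(t)$, and $\log(|\ell(1)|/|\ell(0)|)=R\int_0^1\Rea\nu+\mO(1)$.
\item[(ii)] In general, $\log(|\ell(1)|/|\ell(0)|)\le R\int_0^1|\Rea\nu|+o(R)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Write $\ell=a(e_++re_-)$ in a continuous, piecewise $C^1$ frame of eigenvectors. Then $r(0)=0$ and $r'=-2R\nu r+\mO(1+|r|^2)$, so $r=\mO(1/R)$. It follows that $a'/a=R\nu+\mO(1)$.

(ii) Given $\varepsilon>0$, each $M(t)$ admits a Hermitian norm for which its numerical range has real part less than $|\Rea\nu(t)|+\varepsilon$. This property persists for nearby matrices. So a bounded number of norms suffices along the interval, and each change of norm costs a factor independent of $R$.
\end{proof}

\end{document}
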